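\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bCP{\mathbb{CP}}
\def\fa{\mathfrak{a}}
\def\eps{\varepsilon}

\title{Special Lagrangian cones over spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer the spherical Bernstein problem for special Lagrangian cones in all sufficiently large even dimensions. For each such $n$, there are infinitely many special Lagrangian cones in $\bC^n$ whose links are smoothly embedded spheres, and their densities are unbounded. By the same reduction, we construct a non-flat special Lagrangian cone in $\bC^5$ which is a Lipschitz graph. This gives a solution of the special Lagrangian equation which is $C^{1,1}$ but not $C^2$.
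\end{abstract}

\maketitle

\section{Introduction}

A special Lagrangian cone in $\bC^3$ whose link is a two-sphere must be a plane (\cite{Yau},\cite{Haskins}). Whether this persists in higher dimensions is the Lagrangian form of Chern's spherical Bernstein problem. It asks whether an isolated conical singularity of a special Lagrangian can always be detected topologically. For minimal hypersurfaces, counterexamples were found by Hsiang \cite{Hsiang} and Tomter \cite{Tomter}. The familiar constructions of special Lagrangian cones (\cite{HL},\cite{Joyce},\cite{HK1},\cite{HK2}) produce non-flat examples with many types of link, but not spheres. In this paper, we show that spheres occur in abundance. We call the link of a special Lagrangian cone \emph{special Legendrian}.

\begin{thm}[Main theorem]\label{thm-main}
For every sufficiently large even $n$, the unit sphere $S^{2n-1}\subset\bC^n$ contains a sequence of embedded real analytic special Legendrian submanifolds, each diffeomorphic to $S^{n-1}$, whose volumes tend to infinity.
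\end{thm}

Thus $\bC^n$ contains infinitely many non-congruent area-minimising Lagrangian cones which are homeomorphic to $\bR^n$ and smooth away from the vertex. Projecting the links gives immersed minimal Lagrangian spheres of arbitrarily large volume in $\bCP^{n-1}$. This contrasts with the rigidity in $\bCP^2$, where the embedded minimal Lagrangian tori have also recently been classified \cite{LMY}.

Our method gives a second result, which we now highlight. The gradient graph of $u:\bR^n\to\bR$ is special Lagrangian when the eigenvalues $\lambda_i$ of $D^2u$ satisfy
\begin{equation}\label{eqn-SL}
\sum_{i=1}^n\arctan\lambda_i=\text{constant}.
\end{equation}
Singular viscosity solutions of (\ref{eqn-SL}) were found by Nadirashvili--Vl\u adu\c t \cite{NV1}, Wang--Yuan \cite{WY} and Mooney--Savin \cite{MS}, all with unbounded Hessian. The regularity of $C^{1,1}$ solutions comes down to whether a graphical special Lagrangian cone must be flat, which is true for $n\leq4$ (\cite{Yuan},\cite{NV2}). It is false for $n=5$:

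\begin{thm}\label{thm-graph}
There is a function $u\in C^{1,1}(\bR^5)\setminus C^2(\bR^5)$, homogeneous of degree two and real analytic away from the origin, which satisfies $\sum\arctan\lambda_i=0$ away from the origin.
\end{thm}

Adding quadratics in further variables gives singular $C^{1,1}$ solutions in every dimension $n\geq5$. The function $u$ is built on Cartan's isoparametric cubic, which Nadirashvili--Tkachev--Vl\u adu\c t \cite{NTV} used to construct a non-classical solution of a different Hessian equation. We know of no published example as in Theorem \ref{thm-graph}, although the ansatz is natural enough that the same cone may have been found independently. The proofs of the two theorems do not depend on one another. We do not treat the remaining dimensions in Theorem \ref{thm-main}, nor the existence of smooth non-quadratic entire solutions with bounded Hessian.

Our approach comes from Evans' study of equivariant Lagrangians in $\bCP^2$ \cite{Evans}. There, a Lagrangian is replaced by a profile curve, and the Cieliebak--Goldstein formula \cite{CG} controls the turning of this curve by enclosed areas. A minimal profile curve which nearly hits the singular point of the reduction turns through a right angle, and the two ways round this point are the two smoothings of a Lawlor neck singularity. We use these ideas for the isotropy representations of rank two symmetric spaces. Reduction to geodesics goes back to Hsiang--Lawson \cite{HsL}, and these representations were used for special Lagrangians in $T^*S^n$ by Hashimoto--Mashimo \cite{HM}. The new ingredient is that successive passages through Lawlor necks combine with a large twist to produce a horseshoe.

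The paper is organised as follows. In Section \ref{sec-prelim}, we carry out the reduction and determine when a profile curve closes up to a sphere. In Section \ref{sec-profile}, we study profile curves near a neck and between two necks. We prove the main theorem in Section \ref{sec-main}, and Theorem \ref{thm-graph} in Section \ref{sec-graph}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Equivariant Lagrangians}

We use two orthogonal representations of a group $G$ on $V=\bR^n$. In both, $\fa\subset V$ denotes the plane of diagonal matrices.
\begin{enumerate}
\item[(I)] $G=SO(2)\times SO(k+2)$ acts on real $2\times(k+2)$ matrices, so $n=2k+4$. The positive roots are $x_1,x_2$, with multiplicity $k$, and $x_1\pm x_2$, with multiplicity $1$.
\item[(II)] $G=SO(3)$ acts on trace-free symmetric $3\times3$ matrices, so $n=5$. There are three positive roots, each with multiplicity $1$.
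\end{enumerate}
We recall some standard facts \cite{Helgason}. There is an orthogonal splitting $V=\fa\oplus\bigoplus_\alpha V_\alpha$ over the positive roots, where $\dim V_\alpha=m_\alpha$ is the multiplicity. An element $\xi$ of the Lie algebra acts on $x\in\fa$ by $\xi\cdot x=\sum\alpha(x)\xi_\alpha$, and $\xi\mapsto(\xi_\alpha)$ maps onto $\bigoplus V_\alpha$. Each orbit meets $\fa$ in an orbit of the Weyl group $\mathcal W$. Points of $\fa$ off the walls $\ker\alpha$ have a common stabiliser $M$. The stabiliser $K_\alpha$ of a non-zero point of $\ker\alpha$ acts transitively, with stabiliser $M$, on the unit sphere of $\bR e_\alpha\oplus V_\alpha$. Here $e_\alpha\in\fa$ is a unit normal to the wall.

Extend the action to $\bC^n=V\otimes\bC$, and put $\Delta=\prod\alpha^{m_\alpha}$ on $\fa_\bC=\fa\otimes\bC$. Write $Z=x+iy\in\fa_\bC$ and apply the facts above to $x+ty$ for generic real $t$. This shows that $Z$ has stabiliser $M$ if $\Delta(Z)\neq0$, and that $G$-orbits meet $\fa_\bC$ in $\mathcal W$-orbits.

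Let $Z(t)$ be a Legendrian curve in the unit sphere of $\fa_\bC$ with $\Delta(Z)\neq0$. The tangent space of the cone over $G\cdot Z$ is
\[\bR Z\oplus\bR Z'\oplus\bigoplus\alpha(Z)V_\alpha,\]
and the summands are Hermitian orthogonal. Hence the cone is Lagrangian, its Lagrangian angle modulo $\pi$ is
\begin{equation}\label{eqn-angle}
\arg\big(\Delta(Z)\det(Z,Z')\big),
\end{equation}
and the volume of $G\cdot Z$ is a fixed multiple of $\int|\Delta(Z)||Z'|\,dt$.

\subsection{The Cieliebak--Goldstein formula}

In unitary coordinates on $\fa_\bC$, write $Z=\eta\cdot(\zeta,1)$. We call $\zeta(t)\in\bCP^1$ the \emph{profile curve}. The Legendrian condition is
\begin{equation}\label{eqn-lift}
d\arg\eta=-q\,d\arg\zeta,\qquad q=\frac{|\zeta|^2}{1+|\zeta|^2}.
\end{equation}
Since $\det(Z,Z')=-\eta^2\zeta'$, the angle (\ref{eqn-angle}) is constant if and only if
\begin{equation}\label{eqn-CG}
d\arg\big(\Delta(\zeta,1)\zeta'\big)=n\,q\,d\arg\zeta.
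\end{equation}
The right-hand side integrates to a multiple of the Fubini--Study area swept out by $\zeta$. So (\ref{eqn-CG}) is the form taken here by the Cieliebak--Goldstein formula for triangles; compare \cite[Section 4.3]{Evans}. It is also the geodesic equation of the metric
\begin{equation}\label{eqn-metric}
\frac{|\Delta(\zeta,1)|\,|d\zeta|}{(1+|\zeta|^2)^{n/2}},
\end{equation}
whose length is proportional to the volume of $G\cdot Z$.

\subsection{Closing up}

\begin{lem}\label{lem-close}
In case (I), let $\zeta$ be a geodesic of (\ref{eqn-metric}) which avoids the zeros of $\Delta$ in its interior. Suppose that it extends to a regular $C^1$ arc in $\bCP^1$ joining a zero of $z_1\pm z_2$ to a zero of $z_1z_2$. If $Z$ is a Legendrian lift of this closed arc, then $G\cdot Z$ is an embedded real analytic special Legendrian diffeomorphic to $S^{n-1}$.
\end{lem}

\begin{proof}
Near an endpoint, write $Z(t)=c(t)v+d(t)e_\alpha$ for $t\geq0$, where $v\in\ker\alpha$ is a real unit vector. Here $c,d$ are $C^1$, with $d(0)=c'(0)=0$ and $d'(0)\neq0$. The $K_\alpha$-orbit of the arc is the $C^1$ disc
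\[x\mapsto c(|x|)v+d(|x|)\frac{x}{|x|},\qquad x\in\bR e_\alpha\oplus V_\alpha.\]
Its tangent space at $x=0$ is orthogonal to the $G$-orbit of $Z(0)$. So $G\cdot Z$ is a closed $C^1$ immersed submanifold, and it is special Legendrian by continuity. Morrey's regularity theorem for $C^1$ minimal submanifolds shows that it is real analytic.

Fixing (\ref{eqn-angle}) modulo $\pi$ defines a $\mathcal W$-invariant line field on $\{\Delta\neq0\}\subset S^3$. The open arc $Z$ is a non-periodic leaf, so it is injective. If $w\in\mathcal W$ and the open arcs $wZ$ and $Z$ meet, they coincide. The two endpoints lie on walls of different $\mathcal W$-types, so $w$ fixes both of them. They are linearly independent, so $w=1$. The endpoint orbits are distinct from each other and from the remaining orbits. Hence $G\cdot Z$ is embedded.

Finally, any two walls of different types bound a Weyl chamber. So $G\cdot Z$ is a cohomogeneity one manifold with the same group diagram $M\subset K_\alpha,K_{\alpha'}\subset G$ as the unit sphere of $V$. The two are therefore diffeomorphic.
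\end{proof}

\section{Profile curves in high dimensions}\label{sec-profile}

\subsection{The geodesic equation}

In this section and the next, we work in case (I). Put $\eps=(k+2)^{-1/2}$ and $\zeta=z_1/z_2=e^{\eps(Y+iX)}$. Up to a constant, the metric (\ref{eqn-metric}) is $W\sqrt{dX^2+dY^2}$, where
\[W^2=\Big(s(X)^2+\frac{\sinh^2\eps Y}{\eps^2}\Big)(\cosh\eps Y)^{-2/\eps^2},\qquad s(X)=\frac{\sin\eps X}{\eps}.\]
This depends smoothly on $\eps$ down to $\eps=0$, where $W^2=(X^2+Y^2)e^{-Y^2}$. It is invariant under $X\mapsto-X$, $Y\mapsto-Y$ and $X\mapsto X+\pi/\eps$, so both coordinate axes are geodesics. We call the zeros $(j\pi/\eps,0)$ of $W$ \emph{nodes}. They are the zeros of $z_1\pm z_2$, while the zeros of $z_1z_2$ lie at $Y=\pm\infty$. Our aim is to find arbitrarily long geodesics from a node to $Y=\pm\infty$.

Parametrise by Euclidean arclength, let $\gamma$ be the angle of the tangent, and put $P=W\cos\gamma$. Geodesics satisfy
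\begin{equation}\label{eqn-geo}
\gamma'=\cos\gamma\,\partial_Y\log W-\sin\gamma\,\partial_X\log W,\qquad P'=\partial_XW.
\end{equation}
For $|X|<\pi/2\eps$, the function $\partial_XW$ has the sign of $X$. So a geodesic which is moving away from the vertical axis continues to do so in this strip, with $|P|$ increasing. Since $W\geq|P|$ and $W\to0$ as $|Y|\to\infty$, it crosses the rest of the strip as a graph over $X$.

Put $\kappa(h)=\eps^{-1}\tanh\eps h-\eps\coth\eps h$. We always take $\eps$ small enough that $\kappa(2)\geq1$. Note that $\kappa(h)\to\infty$ as $h\to\infty$ and $\eps\to0$. For $Y\geq h\geq2$,
\begin{equation}\label{eqn-high}
\kappa(h)\leq-\partial_Y\log W\leq Y,\qquad|\partial_X\log W|\leq\min\{1,|X|/Y^2\}.
\end{equation}
In particular, every critical point of $Y$ along a geodesic in $\{Y\geq2\}$ is a non-degenerate maximum. Also $W\leq Ce^{-Y}$ there when $X$ is bounded. Throughout, $c$ and $C$ denote positive constants independent of small $\eps\geq0$.

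\subsection{Twisting between nodes}

For a constant $L$ chosen below, the \emph{state} of a geodesic crossing $X=L$ is $u=(Y,dY/dX)\in\bR^2$. If the geodesic continues as a graph to $X=\pi/\eps-L$, let $\mathcal T(u)$ be the value of $(Y,-dY/dX)$ there. After the reflection $X\mapsto\pi/\eps-X$, this is the state with which it approaches the next node.

\begin{lem}\label{lem-twist}
There is a constant $L$ such that, for small $\eps>0$, the map $\mathcal T$ is defined on $|u|^2\leq1/L$ and $|u|/2\leq|\mathcal T(u)|\leq2|u|$. Moreover, let $r^2\leq1/L$. Consider a path in $\{r/4\leq|u|\leq r\}$ joining the two boundary circles, along which $\arg u$ changes by at most $2\pi$. Then along its image under $\mathcal T$, the argument changes by at least $cr^2\log(1/\eps)-C$ in absolute value.
\end{lem}

\begin{proof}
Let primes denote $X$-derivatives on $[L,\pi/\eps-L]$. Write $(Y,Y')=\rho(\sin\Phi,\cos\Phi)$, $I=s\rho^2$ and $g=s'/s$. We have $|g|\leq1/s$, $\eps\leq1/s$, $g'=-s^{-2}$ and $\int s^{-2}\leq2/L$. As long as $I\leq2$, the geodesic equation gives
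\[Y''=(1+Y'^2)(\partial_Y\log W-Y'\partial_X\log W)=-Y-gY'-YY'^2+O(\rho s^{-2}).\]
Hence
\begin{align*}
(\log I)'&=-g\cos2\Phi-2\rho^2\sin\Phi\cos^3\Phi+O(s^{-2}),\\
\Phi'&=1+g\sin\Phi\cos\Phi+\rho^2\sin^2\Phi\cos^2\Phi+O(s^{-2}).
\end{align*}
The coefficients $g$ and $\rho^2$ are $O(s^{-1})$, their derivatives are $O(s^{-2})$, and $\Phi'=1+O(s^{-1})$. So integration by parts shows that the product of either coefficient with a trigonometric polynomial in $\Phi$ of mean zero has integral $O(1/L)$ over any subinterval.

For large $L$, it follows that $I$ stays within a factor of $2$ of $I(L)\leq1$. This proves the first statement. Since $\sin^2\Phi\cos^2\Phi$ has mean $1/8$, the total increase of $\Phi$ is
\[\frac\pi\eps-2L+\frac18\int\frac Is\,dX+O(1),\qquad\text{where}\quad\int\frac{dX}s=2\log\cot\frac{\eps L}2.\]
At the outer end of the path, $I\geq s(L)r^2/2$ throughout. At the inner end, $I\leq s(L)r^2/8$. The second statement follows.
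\end{proof}

We fix this $L$, and assume that $\eps$ is small compared with $1/L$.

\subsection{Passing a node}

The next lemma describes the two ways round a neck; compare the inner period in \cite[Section 4.4]{Evans}. Convergence of geodesics means smooth convergence on compact arcs away from the nodes.

\begin{lem}\label{lem-node}
For each angle $\theta$, there is a unique geodesic $R_\theta$ leaving the origin in the direction $\theta$. It depends smoothly on $(\theta,\eps)$, and every geodesic which ends at the origin is one of these, reversed.

Suppose that $\eps_j\to\eps$, and that geodesics $c_j$ which miss the origin converge to $R_\theta$ traversed inwards. Then, along a subsequence, their continuations converge to $R_{\theta+\pi/2}$ or to $R_{\theta-\pi/2}$.
\end{lem}

\begin{proof}
Write $X+iY=\varrho e^{i\vartheta}$. Near the origin, $\log W-\log\varrho$ is smooth with gradient $O(\varrho)$. After multiplying by $\varrho$, the geodesic equations become the smooth system
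\[\dot\varrho=\varrho\cos(\gamma-\vartheta),\qquad\dot\vartheta=\sin(\gamma-\vartheta),\qquad\dot\gamma=-\sin(\gamma-\vartheta)+O(\varrho^2).\]
The circle $\{\varrho=0,\gamma=\vartheta\}$ consists of equilibria with normal eigenvalues $1$ and $-2$. The unstable manifold theorem gives existence, uniqueness and smooth dependence of $R_\theta$, with $\gamma=\theta+O(\varrho^2)$ along it.

In arclength, $(\gamma+\vartheta)'=O(\varrho)$. The image of a geodesic under the squaring map has direction $\gamma+\vartheta$ and speed $2\var\varrho$, so it has uniformly bounded curvature. Hence a geodesic ending at the origin has a limiting direction. Likewise, the images of the $c_j$ subconverge in $C^1$ to a curve passing straight through $0$. Taking square roots gives the last statement.
\end{proof}

For $|\theta|<\pi/2$, the ray $R_\theta$ is a graph over $(0,L]$. Let $F(\theta)$ be its state, and call $t=\pi/2-|\theta|$ its \emph{tilt}. The map $F$ is smooth and odd, and vanishes only at $0$. Also $F'(0)\neq0$, since the corresponding Jacobi field is non-trivial. So $|F(\theta)|$ is comparable to $|\theta|$ for small $\theta$. Rays of small tilt behave very differently, and this asymmetry drives the construction.

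\begin{lem}\label{lem-steep}
If the tilt $t$ is small, then $|F(\theta)|\geq c/\log(1/t)$.
\end{lem}

\begin{proof}
We may assume that $\theta>0$ and $|F(\theta)|\leq1$. On a small fixed circle about the origin, $\cos\gamma$ vanishes at $t=0$ with positive $t$-derivative. So $P\geq ct$ from there on. The ray follows the vertical axis past $Y=3$, and then attains a maximum $Y_*$ at some $X<L$. There $W=P\geq ct$, so $Y_*\leq C\log(1/t)$. By (\ref{eqn-high}), the curvature near this point is at most $Y_*+1$. Hence $Y\geq2$ on an $X$-interval of length at least $c/Y_*$.

Now $D=s^2-P^2$ vanishes at $X=0$, and by (\ref{eqn-geo})
\[\frac{dD}{dX}=(s^2)'\Big(1-(\cosh\eps Y)^{-2/\eps^2}\Big)\geq0.\]
Therefore $D(L)\geq c/Y_*^2$. On the other hand, $P^2=W^2/(1+(dY/dX)^2)$ gives $D(L)\leq C|F(\theta)|^2$.
\end{proof}

Consequently, if $r$ is small and $|F(\theta)|\leq2r$, then one of the following holds:
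\begin{equation}\label{eqn-dich}
|\theta|\leq Cr\quad(\text{the ray is \emph{shallow}}),\qquad\text{or}\qquad t\leq e^{-c/r}\quad(\text{the ray is \emph{steep}}).
\end{equation}
The states of the shallow rays form an arc $\Gamma$ in the disc $|u|\leq2r$ which is $C^1$-close to a diameter.

We need one more estimate, which keeps certain geodesics away from $Y=\pm\infty$.

\begin{lem}\label{lem-height}
Given a small $r>0$, there is a constant $H$ such that the following holds for all sufficiently small $\eps$. A geodesic which is a graph over $[0,L]$, and whose state satisfies $r/8\leq|u|\leq2r$, lies in $|Y|\leq H$.
\end{lem}

\begin{proof}
Where $Y\geq h\geq2$, equations (\ref{eqn-geo}) and (\ref{eqn-high}) give
\begin{equation}\label{eqn-turn}
d\gamma\leq-\kappa(h)\,dX+X\,|dY|/Y^2.
\end{equation}
Since $Y$ has no local minimum there, any interval on which $|Y|\geq h$ has length at most $(\pi+2L/h)/\kappa(h)$.

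If the lemma fails, there are $\eps_j\to0$ and graphs with $\max Y=Y_j\to\infty$, attained at points $X_j$. We have $P\leq W\to0$ at $X_j$. We claim that $X_j\to0$. If $X_j\geq\delta>0$, the bound above gives a point with $X\in[\delta/2,\delta]$ and $|Y|$ bounded independently of $j$. Along the preceding arc of length $\delta/4$, the quantity $P'=\partial_XW$ is bounded below by a positive constant. As $P$ is positive and increasing, this is a contradiction.

After $X_j$, the graph descends monotonically to $Y=2$, which it reaches at some $X=b_j$. The descent from $Y_j$ to $Y_j/2$ takes an $X$-interval of length $o(1)$. So it contains a point with $X=o(1)$ and $\gamma=-\pi/2+o(1)$. Integrating (\ref{eqn-turn}) with $h=2$ from this point gives $b_j\leq b_j/2+o(1)$. Thus the descending arcs converge to the vertical axis. By Lemma \ref{lem-node}, their continuations converge to the horizontal axis. So $u\to0$, a contradiction.
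\end{proof}

\section{The proof of the main theorem}\label{sec-main}

We now follow a family of geodesics as it arrives at a node. Part of the family ends at $Y=+\infty$. Another part goes round the node and emerges ready to be twisted again.

\begin{prop}\label{prop-pass}
Let $r>0$ be small, and then let $\eps>0$ be sufficiently small. Let $u(\lambda)$ be a path in $\{r/8\leq|u|\leq2r\}$ along which the argument changes by at least $4\pi$ in absolute value. Let $c_\lambda$ be the geodesic crossing $X=L$ to the left with state $u(\lambda)$.
\begin{enumerate}
\item Some $c_\lambda$ tends to $Y=+\infty$ without meeting a node, and extends to a regular $C^1$ arc in $\bCP^1$ at that end.
\item There is a closed interval of $\lambda$ for which $c_\lambda$ is a graph over $[-L,L]$ missing the origin, with the following property. The values $v(\lambda)$ of $(Y,-dY/dX)$ at $X=-L$ form a path in $\{r/4\leq|v|\leq r\}$ joining the two boundary circles, along which the argument changes by at most $2\pi$.
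\end{enumerate}
\end{prop}

\begin{proof}
A geodesic entering with a small state follows the horizontal axis towards the origin, and hits it on this approach precisely when its state lies on $\Gamma$. Otherwise, by Lemma \ref{lem-node}, it turns up or down and follows the vertical axis past $|Y|=3$. The choice is locally constant off $\Gamma$, and is reversed by $u\mapsto-u$. So the geodesics turn upwards on one of the two open half-discs cut out by $\Gamma$.

Our path crosses this half-disc from one half of $\Gamma$ to the other. After restricting and reparametrising, we may assume that $\lambda\in[0,1]$, that $c_\lambda$ turns upwards for $0<\lambda<1$, and that
\[u(0)=F(\theta_0),\qquad u(1)=F(\theta_1),\qquad\theta_0,\,-\theta_1\in[cr,Cr].\]
As $\lambda\to0$, the continuation of $c_\lambda$ past the node converges to $R_{\theta_0+\pi/2}$, which moves to the left. As $\lambda\to1$, it converges to $R_{\theta_1+\pi/2}$, which moves to the right.

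(1) Consider the first critical point of $Y$ along $c_\lambda$ after it reaches $Y=3$, if there is one. It is non-degenerate, so it persists under perturbation. The tangent there points either left or right, and both are open conditions on $\lambda$. On the two limiting rays, $\gamma$ turns towards the horizontal at a rate of at least $1$ per unit of $X$ while $Y\geq2$ is increasing. So they have such critical points, where they point left and right respectively. By connectedness, $Y$ increases forever along some $c_\lambda$.

If $Y$ had a finite limit, translates of $c_\lambda$ would converge to a horizontal geodesic in $\{Y\geq3\}$, contradicting (\ref{eqn-high}). So $Y\to\infty$. For our fixed $\eps$, equation (\ref{eqn-geo}) gives
\[\frac{d\cos\gamma}{dY}=(-\partial_Y\log W)\cos\gamma+O(e^{-2\eps Y}),\qquad-\partial_Y\log W\geq1.\]
Since $\cos\gamma$ is bounded, this forces $\cos\gamma=O(e^{-2\eps Y})$. Hence $X$ converges, and the curve is regular and $C^1$ up to its endpoint in the coordinate $1/\zeta$.

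(2) Say that $c_\lambda$ \emph{crosses} if $X$ decreases along it until it reaches the vertical axis at a point other than the origin. This is an open condition, as the axis is a geodesic. A geodesic moving away from the axis continues to do so. Therefore $c_\lambda$ crosses for $\lambda$ near $0$, and does not cross for $\lambda$ near $1$. Let $\lambda_*\in(0,1)$ be the first parameter for which it does not cross. Then $v$ is defined and continuous on $(0,\lambda_*)$.

We claim that $c_{\lambda_*}$ hits the origin. By Lemma \ref{lem-height}, the arcs of $c_\lambda$ over $[0,L]$ lie in $|Y|\leq H$ for $\lambda<\lambda_*$. Their lengths are also bounded. Indeed, apart from the first and last, each maximal subarc on which $Y$ is monotone has an endpoint where $|Y|$ has a local maximum. Such points avoid a fixed disc about the origin, in which $\partial_Y\log W$ has the sign of $Y$. So the tangent is horizontal at this endpoint, and the curvature is bounded nearby. The length of the subarc is then at most a fixed multiple of the length of its $X$-interval. Passing to the limit, $c_{\lambda_*}$ reaches the vertical axis with $X$ decreasing. As it does not cross, it hits the origin.

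Thus $c_{\lambda_*}$ is a reversed ray with state $u(\lambda_*)\notin\Gamma$. By (\ref{eqn-dich}), it is steep, with tilt $t\leq e^{-c/r}$. As $\lambda\uparrow\lambda_*$, Lemma \ref{lem-node} shows that the continuation of $c_\lambda$ converges to a ray making an angle $t$ with the negative horizontal axis. So
\[\lim_{\lambda\uparrow\lambda_*}|v(\lambda)|\leq Ce^{-c/r}<r/4.\]
At the other end, $R_{\theta_0+\pi/2}$ is the mirror image of a ray of tilt $\theta_0\in[cr,Cr]$. So Lemma \ref{lem-steep} gives
\[\lim_{\lambda\downarrow0}|v(\lambda)|\geq\frac c{\log(C/r)}>r.\]
Hence $v$ traverses the annulus $\{r/4\leq|v|\leq r\}$ on some closed subinterval of $(0,\lambda_*)$. Finally, $v(\lambda)\notin\Gamma$, since $c_\lambda$ crosses the axis away from the origin. So $\arg v$ changes by less than $2\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Fix $r$ small. Then take $n=2k+4$ so large that Proposition \ref{prop-pass} applies and the lower bound in Lemma \ref{lem-twist} exceeds $4\pi$.

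Begin with the shallow rays whose states run along $\Gamma$ from $|u|=r/4$ to $|u|=r$. By Lemma \ref{lem-twist}, they approach the next node with a path of states satisfying the hypothesis of Proposition \ref{prop-pass}. By part (2) of that proposition, a closed subfamily goes round this node and leaves with a path of states satisfying the hypothesis of Lemma \ref{lem-twist}. Here we use the symmetries of $W$ to identify the nodes.

For any $j\geq0$, we can repeat this step $j$ times and then apply part (1) at the following node. We obtain a geodesic which starts at a node, meets no other node, and ends at a zero of $z_1z_2$. It is a regular $C^1$ arc up to both ends. By Lemma \ref{lem-close}, it gives an embedded special Legendrian sphere. The geodesic crosses $j+1$ of the strips between consecutive nodes, staying near the horizontal axis on the middle of each. So its length, and hence the volume of the sphere, tends to infinity with $j$.
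\end{proof}

\section{A graphical cone in $\bC^5$}\label{sec-graph}

\subsection{The equation}

We now work in case (II), with new notation. Choose the polar angle $\theta$ on $\fa$ so that the roots are proportional to $|x|\sin(\theta+j\pi/3)$ for $j=0,1,2$. An even, $2\pi/3$-periodic function $f$ defines a $G$-invariant function $u$ on $V$, equal to $|x|^2f(\theta)$ on $\fa$. Put
\[p=2f,\qquad b=-f',\qquad c_j=\cot(\theta+j\pi/3).\]
The Hessian of $u$ has eigenvalues $\mu_j=p-bc_j$ on the three root spaces, and is $\left(\begin{smallmatrix}p&-b\\-b&p-b'\end{smallmatrix}\right)$ on $\fa$. Set
\[T=\arctan p+\sum_j\arctan\mu_j,\qquad B=\frac{b^2}{1+p^2}.\]
Taking a Schur complement in the $2\times2$ block, we see that $\sum\arctan\lambda_i=0$ is equivalent to
\begin{equation}\label{eqn-ode}
|T|<\frac\pi2,\qquad p'=-2b,\qquad b'=p(1-B)+(1+B)\tan T.
\end{equation}

For each $a\in(0,\pi/3)$, there is a unique even analytic solution near $\theta=0$ with $p(0)=\tan a$, and it depends continuously on $a$. To see this, put $b=\theta\tilde b$ and use $\log\theta$ as time. We obtain an analytic system for $(\theta,p,\tilde b)$. It has the curve of equilibria
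\[\theta=0,\qquad p=\tan a,\qquad\tilde b=\tan a+\tan(3a/2),\]
with eigenvalues $1,0,-2$. The solution is the unstable manifold of the equilibrium, and it is even by uniqueness. Note that $b'(0)>0$.

\begin{lem}\label{lem-continue}
The solution continues, with $b>0$, up to and slightly beyond $\theta_a$, the smaller of $\pi/6$ and the first zero of $p$. The number $\theta_a$ depends continuously on $a$.
\end{lem}

\begin{proof}
Put $K=\cot3\theta$ and $A=1+ip$. The elementary symmetric functions of the $c_j$ are $3K$, $-3$ and $-K$, so
\[\Pi:=\prod(1+i\mu_j)=A^3+3Ab^2-iKb(3A^2+b^2).\]
Hence $Q:=-\partial_bT=-\operatorname{Im}(\partial_b\Pi/\Pi)$ satisfies
\begin{equation}\label{eqn-Q}
|\Pi|^2Q=3K(1+p^2-b^2)^2+12bp\,(1+p^2-Kbp+K^2b^2).
\end{equation}
For $0<\theta\leq\pi/6$ and $p,b\geq0$, we get $Q\geq0$, with strict inequality if $p,b>0$. In this range $c_0>0$, $c_2<0$ and $0\leq c_1<1$. So $T$ decreases from $4\arctan p$ at $b=0$ to a limit of at least $-\pi/2$ as $b\to\infty$. By analyticity in $b$,
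\begin{equation}\label{eqn-T}
-\pi/2<T\leq4\arctan p.
\end{equation}

Let $(0,\theta_*)\subset(0,\pi/6)$ be the maximal interval on which the solution exists with $p,b>0$. We work on $[\theta_*/2,\theta_*)$, where $p$ decreases to a limit $p_*\in[0,\sqrt3)$.

We first show that $T$ stays away from $\pi/2$. If $p_*=0$, this follows from (\ref{eqn-T}). Suppose $p_*>0$. Then $b'>0$ whenever $b$ is small, so $b$ has a positive lower bound. Along the solution,
\[T'=bE-Qb',\qquad E=\sum_j\frac{c_j^2-1}{1+\mu_j^2}-\frac2{1+p^2},\]
and $b'\geq\tan T-p>0$ when $T\geq\pi/3$. For large $b$, the terms $j=0,2$ in $E$ are small and the term $j=1$ is negative, so $E<0$. For $b$ in a bounded range, $bE$ is bounded and $Q$ has a positive lower bound by (\ref{eqn-Q}). In both cases, $T'<0$ when $T$ is close to $\pi/2$, as required.

It follows that $b'\leq C(1+b^2)$, so $(\log(1+b))'\leq C(1+b)$. Since $\int b\leq p(0)/2$, we deduce that $b$ is bounded. By (\ref{eqn-T}) and compactness, $T$ also stays away from $-\pi/2$, and the solution extends past $\theta_*$. We have $b(\theta_*)>0$. For $p_*>0$ this was shown above, and for $p_*=0$ it holds because the solution is not identically zero. Hence $\theta_*=\theta_a$. Continuity holds because $p'(\theta_a)<0$.
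\end{proof}

Our task is to find $a$ for which the first zero of $p$ is exactly $\pi/6$.

\subsection{The profile curve}

For $Z=x+i\nabla u(x)$ with $x\in\fa$ and $|x|=1$, we use the coordinates
\[\eta=Z_1+iZ_2=e^{i\theta}(1+b+ip),\qquad\eta\zeta=Z_1-iZ_2=e^{-i\theta}(1-b+ip).\]
Then $\Delta(\zeta,1)$ is a multiple of $1-\zeta^3$. For $0<\theta<\theta_a$, we have $0<|\zeta|<1$, and we write $\zeta=e^{-\tau+i\phi}$. The curve leaves $\zeta=1$ in the direction $\pi/2+\beta$, where $\beta=\pi-5a/2$. In particular, $\phi'(0)>0$ if $a>\pi/5$. Put
\[d=\frac{2\pi}3-\phi,\qquad\delta=\arg\eta-\frac\pi6=\theta+\arctan\frac p{1+b}-\frac\pi6,\qquad\psi=-\arg(1-\zeta^3).\]
Let $\phi+\pi/2+\sigma$ be the direction of the tangent to $\zeta$, so that $\sigma=\beta$ and $\psi=\pi/2-\beta$ initially. Then (\ref{eqn-lift}) and the integrated form of (\ref{eqn-CG}) give
\begin{equation}\label{eqn-S}
\frac{d\tau}{d\phi}=\tan\sigma,\qquad\frac{d\delta}{d\phi}=-q=-\frac1{1+e^{2\tau}},\qquad\sigma=S+\psi,\qquad S:=d-5\delta.
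\end{equation}
We record three further facts.
\begin{enumerate}
\item[(a)] Since $\phi+2\arg\eta=\arg((1+ip)^2-b^2)<\pi$, we have $d>2\delta$ for $\theta<\theta_a$.
\item[(b)] The angular momentum of a geodesic of (\ref{eqn-metric}) has the sign of $\phi'$, and its derivative has the sign of $\sin3\phi$. Suppose that $\phi'(0)>0$ and $\phi$ is non-decreasing. Then $\phi'$ does not vanish while $\phi\leq\pi/3$, and it changes sign at any zero with $\phi\in(\pi/3,2\pi/3)$. In the latter range, $-\pi/2<\psi<0$.
\item[(c)] Since $\eta+\overline{\eta\zeta}=2e^{i\theta}$, the equality $\theta=\pi/6$ implies $\sin\delta=e^{-\tau}\sin(d-\delta)$.
\end{enumerate}

Call $a\in(\pi/5,\pi/3)$ \emph{good} if there is $\theta_1<\theta_a$ such that $\delta(\theta_1)=0$ and $\phi'>0$ on $[0,\theta_1]$. By (\ref{eqn-S}), this is an open condition. As in the period estimates of \cite{Evans}, we test it by comparing the profile curve with a spiral and estimating the area swept out.

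\begin{lem}\label{lem-good}
Every $a$ sufficiently close to $\pi/3$ is good.
\end{lem}

\begin{proof}
Since $\beta\to\pi/6$, we may assume that $0<\tan\beta<3/5$. We follow the curve as long as $\delta\geq0$, $\phi'>0$ and $\theta<\theta_a$, and use $\phi$ as the parameter. If $\theta_a$ is reached with $\delta\geq0$, then $\theta_a=\pi/6$, because $p=0$ implies $\delta=\theta-\pi/6$. By (c), it therefore suffices to show that $|\sigma|$ cannot reach $\pi/2$ and that
\begin{equation}\label{eqn-goal}
e^{-\tau}\sin(d-\delta)>\sin\delta,
\end{equation}
up to and including the end of this arc.

\emph{Step 1: $\phi\leq\pi/3$.} Here $|\sigma|<\pi/2$ by (b). Differentiating $\sigma=S+\psi$ gives
\[2\frac{d\sigma}{d\phi}=-5\tanh\tau+3\,\frac{\sinh3\tau-\tan\sigma\sin3\phi}{\cosh3\tau-\cos3\phi}.\]
Suppose that $\tan\sigma$ reaches $3/5$ for a first time. There $0<\tau\leq\phi\tan\sigma\leq\pi/5$. Put $U_1=\cosh3\tau-1$ and $U_2=1-\cos3\phi$. The numerator above is at most
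\[(\sinh3\tau-3\tau)+3\tau\Big(1-\frac{\sin3\phi}{3\phi}\Big)\leq\tau U_1+\frac32\tau U_2.\]
Using $\tanh\tau\geq\tau-\tau^3/3$, $\tau^2<2/5$, $U_1\geq9\tau^2/2$ and $U_2\leq2$, we obtain
\[\frac{2(U_1+U_2)}\tau\frac{d\sigma}{d\phi}\leq\Big(\frac{5\tau^2}3-2\Big)U_1+\Big(\frac{5\tau^2}3-\frac12\Big)U_2\leq-6\tau^2+\frac{10}3\tau^2<0,\]
a contradiction. Hence $\tau\leq3\phi/5\leq\pi/5<\log2$.

Since $q\geq(1-\tau)/2$, we get $\int_0^\phi q\geq\phi/3$, and so $\delta<\pi/6-\phi/3\leq d/4$. If $\delta>0$, then
\[\frac{\sin(d-\delta)}{\sin\delta}>\frac{\sin(3d/4)}{\sin(d/4)}=1+2\cos\frac d2\geq2.\]
This proves (\ref{eqn-goal}), which is clear if $\delta=0$. At $\phi=\pi/3$, we have $\delta<\pi/18$, so $S>0$.

\emph{Step 2: $\phi\geq\pi/3$.} As long as $S\geq0$, we have $-\pi/2<\sigma\leq S\leq d\leq\pi/3$. Integrating $d\tau/d\phi\leq\tan d$ gives
\begin{equation}\label{eqn-tau}
\tau<\log(4\cos d).
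\end{equation}
We claim that $S$ stays positive. Suppose that it first vanishes at $\phi_2\leq2\pi/3$. On $[\pi/3,\phi_2]$, (\ref{eqn-tau}) gives $dS/d\phi=5q-1\geq-12/17$. So $S<\pi/4$ and $\tan S\leq4S/\pi$ there. Put $U=\int_{\pi/3}^\phi S$. As $q$ is convex in $\tau\geq0$,
\[\frac{d^2U}{d\phi^2}=5q-1\geq-\frac85(\tau-\log2)\geq-\frac{32}{5\pi}U>-\frac94U\qquad\text{for }\phi>\pi/3.\]
With $x=\frac32(\phi-\pi/3)$, the function $S\sin x-\frac32U\cos x$ is therefore strictly increasing from $0$. But it is non-positive at $\phi_2$, where $x\leq\pi/2$. This proves the claim.

Hence $\delta<d/5$, and in particular $d>0$. If $\delta>0$, then
\[\frac{\sin(d-\delta)}{\sin\delta}>\frac{\sin(4d/5)}{\sin(d/5)}=4\cos\frac d5\cos\frac{2d}5\geq4\cos d.\]
Together with (\ref{eqn-tau}), this proves (\ref{eqn-goal}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-graph}]
Let $(a_*,\pi/3)$ be a maximal interval of good values, so that $a_*\geq\pi/5$ and $a_*$ is not good. Let $\theta_1$ be a subsequential limit of the corresponding points $\theta_1(a)$ as $a\downarrow a_*$. For the solution with parameter $a_*$, we have $\theta_1\leq\theta_{a_*}$ and $\delta(\theta_1)=0$.

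The solution with $a=\pi/5$ is explicit:
\[p=\tan\frac\pi5\,\cos^2\theta-\tan\frac{3\pi}{10}\,\sin^2\theta.\]
Its profile curve lies on the real diameter, and $\arg\eta\equiv\pi/5$, so $\delta$ does not vanish. Thus $a_*>\pi/5$.

Suppose that $\theta_1<\theta_{a_*}$. On $[0,\theta_1]$, we have $\phi'\geq0$ and $\delta\geq0$, so $\phi<2\pi/3$ by (a). By (b), the only possible zero of $\phi'$ is at $\theta_1$, with $\phi>\pi/3$. But there $\sigma=d+\psi\in(-\pi/2,\pi/3)$, so $\phi'>0$. Then $a_*$ is good, a contradiction.

Hence $\theta_1=\theta_{a_*}$, so either $p(\theta_1)=0$ or $\theta_1=\pi/6$. Since $\delta(\theta_1)=0$, both hold. The equation is invariant under $f(\theta)\mapsto-f(\pi/3-\theta)$, and is regular at $\pi/6$ by Lemma \ref{lem-continue}. So $f$ is odd about $\pi/6$, as well as even about $0$. It therefore extends to an even analytic function on $\bR$ with $f(\theta+\pi/3)=-f(\theta)$.

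Such a function is an analytic function of $\cos3\theta$, which is a constant multiple of $\det x/|x|^3$. So $u$ is analytic on $V\setminus\{0\}$. It satisfies $\sum\arctan\lambda_i=0$ there, and its Hessian is homogeneous of degree zero and hence bounded. If $u$ were $C^2$, it would be a quadratic form. This is impossible, since $u\not\equiv0$ and $u(-x)=-u(x)$.
\end{proof}

\end{document}
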